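\documentclass[12pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{tha}{Theorem A}
\newtheorem*{thb}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Cal}{\mathcal}
\newcommand{\lea}{\lessapprox}

\begin{document}
\title[A priori estimates for the cohomological equation]
{A priori estimates for the cohomological equation of translation flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cohomological equation, translation flows, Hodge norm, Teichm\"uller flow}
\maketitle
\tableofcontents

\section{Introduction}

We give short proofs of Forni's two theorems on the Sobolev regularity of solutions of the cohomological equation for translation flows (\cite{F07}, Theorems A1 and B1). For \emph{almost every} translation surface we recover the sharp loss of $1+\epsilon$ derivatives, together with the uniform bounds on the solution. The only dynamical tools are the ergodic theorems of Birkhoff and Oseledets, and the Kontsevich--Zorich cocycle is not assumed to be hyperbolic. For an \emph{arbitrary} surface, an independent Hilbert space argument lowers the loss in \cite{F07} from $3+\epsilon$ to $1+\epsilon$.

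In higher genus the equation was first solved by Forni \cite{F97}, by harmonic analysis. That method gives the loss $3+\epsilon$ in \cite{F07} and in the later paper \cite{F20}. Marmi, Moussa and Yoccoz \cite{MMY05} introduced a second method, for interval exchange transformations of Roth type: Birkhoff sums are bounded by means of Rauzy--Veech induction, and the Gottschalk--Hedlund theorem then provides a solution. It was developed further in \cite{MY16} and \cite{FMM}. Flows renormalized by a pseudo-Anosov map are treated by transfer operators in \cite{FGL}. The proof of the sharp theorem in \cite{F07} draws on both harmonic analysis and renormalization. It also requires smoothing operators adapted to the cone points, a spectral gap for cocycles on bundles of distributions, and an interpolation theory relative to the obstructions. The proof given here needs none of these ingredients.

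\smallskip
Let $q$ be an orientable holomorphic quadratic differential on a closed Riemann surface $M$ of genus $g\geq 1$, and let $\Sigma$ be its set of zeros (one marked point if $g=1$). Write $q^{1/2}=dx+i\,dy$, let $S,T$ be the vector fields on $M\setminus\Sigma$ dual to $dx,dy$, and put
\[
S_\theta:=\cos\theta\,S+\sin\theta\,T,\qquad \theta\in S^1 .
\]
Regularity is measured in the weighted Sobolev spaces $(H^s_q,|\cdot|_s)$ of \cite{F07}, whose definition is recalled in \S\ref{ss:def}. For $r\geq0$, let $B^r_q\subset H^r_q$ be the Banach space defined by the norm
\[
|u|_{r,\infty}^2:=|u|_r^2+\sum_{i+j\leq [r]}|S^iT^ju|^2_{L^\infty}.
\]
The space $\Cal I^s_{q,\theta}$ of \emph{invariant distributions} consists of the bounded functionals on $H^s_q$ which vanish on $S_\theta H^{s+1}_q$. In \S\ref{ss:general} we prove the following.

\begin{tha}
Let $q$ be any orientable holomorphic quadratic differential. Let $k\geq1$ be an integer, $s>k$ and $r<k-1$. For almost every $\theta\in S^1$ there is a constant $C_{r,s}(\theta)$ with the following property. If $f\in H^s_q$ is annihilated by $\Cal I^s_{q,\theta}$, then $S_\theta u=f$ has a solution $u\in H^r_q$ with
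\[
|u|_r\leq C_{r,s}(\theta)\,|f|_s .
\]
\end{tha}

Theorem A1 of \cite{F07} is the case $k\geq3$, $r<k-3$. Characters of the torus show that no estimate of this kind holds with $s-r<1$.

A measure on a stratum is \emph{$SO(2,\R)$-absolutely continuous} if its conditional measures on the orbits of the rotation group are absolutely continuous. The main result, proved in \S\ref{ss:generic}, is the following.

\begin{thb}
Let $\mu$ be an $SO(2,\R)$-absolutely continuous probability measure, invariant under the Teichm\"uller flow, on a stratum of orientable quadratic differentials of area one. Let $s>1$ and $0\leq r<s-1$. For $\mu$-almost every $q$ and Lebesgue almost every $\theta\in S^1$ there is a constant $C_{r,s}(q,\theta)$ with the following property. If $f\in H^s_q$ is annihilated by $\Cal I^s_{q,\theta}$, then $S_\theta u=f$ has a solution $u\in B^r_q$ with
\[
|u|_{r,\infty}\leq C_{r,s}(q,\theta)\,|f|_s .
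\]
For $\theta=0$ the conclusion holds $\mu$-almost everywhere for every invariant probability measure $\mu$.
\end{thb}

Theorem B1 of \cite{F07} is the case in which all Kontsevich--Zorich exponents of $\mu$ are non-zero. That paper also counts and classifies the invariant distributions (Theorems A2, B2 and C). We neither reprove nor use those results, and we take only definitions from \cite{F07}.

\smallskip
By the Hahn--Banach theorem, both statements reduce to an estimate of a \emph{smooth} function $v$ in terms of $f=S_\theta v$, so no obstruction has to be constructed. For Theorem B, with $\theta=0$, we approximate the form $f\,dx$ by a closed form in each metric along the Teichm\"uller orbit. The existence of $v$ rules out fast growth of the cohomology classes of these forms, and Oseledets' theorem turns this into a bound which does not depend on the size of $v$ (Lemma~\ref{lem:exact}). Two applications of this lemma give the Sobolev estimate. The uniform estimate follows by averaging over rectangles.

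Several of the ideas are borrowed. The Hodge norm and the Poincar\'e inequality along a Teichm\"uller orbit are used in \cite{F02}, Lemma 8.2, and with interpolation in \cite{F07}, to solve the equation for data which come from harmonic forms. Estimating the derivative of the datum first, and summing errors forwards or backwards according to the Lyapunov exponent, are features of \cite{MMY05} and \cite{MY16}. Hyperbolicity is not required in \cite{MMY05} either. The factorization of $S_\theta$ used for Theorem A is from \cite{F97}. The gain of two derivatives comes from combining it with a classical bound of scattering theory, due to de Branges \cite{dB} and to Birman and \`Entina \cite{BE}.

\section{Weighted Sobolev spaces}

\subsection{Definitions}\label{ss:def}
Functions are integrated against the area form $dx\wedge dy$, and $|\cdot|_0$ is the norm of the corresponding space $L^2_q$. We use two basic facts.

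First, the space $H^1_q$ of all $u\in L^2_q$ with $Su,Tu\in L^2_q$ is the ordinary first Sobolev space of $M$, and $C_0^\infty(M\setminus\Sigma)$ is dense in it. Indeed, the Dirichlet integral is conformally invariant and points have zero capacity (see \cite{F02}, \S 6.2). By density, for $u,v\in H^1_q$,
\begin{equation}\label{eq:parts}
\langle Su,v\rangle=-\langle u,Sv\rangle,\quad
\langle Tu,v\rangle=-\langle u,Tv\rangle,\quad
\langle Su,Tv\rangle=\langle Tu,Sv\rangle .
\end{equation}
In particular $Su$ and $Tu$ have zero average.

Second, the form $|Su|_0^2+|Tu|_0^2$ on $H^1_q$ has an $L^2_q$-orthonormal basis of eigenfunctions $e_n$, with eigenvalues $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$, and $\lambda_n\geq cn$ for some $c>0$ (\cite{F97}, Theorems 2.3 and 2.5).

Let $H^\infty_q$ be the space of smooth functions $u$ on $M\setminus\Sigma$ with $S^iT^ju\in L^2_q$ for all $i,j$. Define
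\begin{align}
|u|_\sigma^2&:=\sum_n(1+\lambda_n)^\sigma|\langle u,e_n\rangle|^2, && -1\leq\sigma\leq1,\label{eq:norm1}\\
|u|_{k+\sigma}^2&:=\sum_{i+j\leq k}|S^iT^ju|_\sigma^2, && k\in\N,\ 0\leq\sigma<1.\label{eq:norm2}
\end{align}
For $s\geq0$, $H^s_q$ is the completion of $H^\infty_q$ in the norm $|\cdot|_s$, and $H^{-s}_q$ is its dual. Taking $\sigma=1$ in \eqref{eq:norm2} gives a norm equivalent to $|\cdot|_{k+1}$.

The differential $q^\theta:=e^{-2i\theta}q$ has horizontal field $S_\theta$. It defines the same spaces $H^s_q$ and $B^r_q$ as $q$, with equivalent norms.

\subsection{Hilbert--Schmidt embeddings}
The next lemma is needed only for Theorem A.

\begin{lemma}\label{lem:HS}
If $k\geq1$ is an integer, $r<k-1$ and $s>k$, then the inclusions $H^k_q\to H^r_q$ and $H^s_q\to H^{k-1}_q$ are Hilbert--Schmidt.
\end{lemma}

\begin{proof}
Let $m\geq-1$ be an integer and $m\leq a<b\leq m+1$. Then the singular values of $H^b_q\to H^a_q$ satisfy $s_n=O(n^{-(b-a)/2})$. For $m\leq0$ this is read off from \eqref{eq:norm1}. For $m>0$, formula \eqref{eq:norm2} exhibits the inclusion as a restriction of a finite direct sum of copies of $H^{b-m}_q\to H^{a-m}_q$.

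We may assume $r>k-2$ and $s<k+1$. Factor the first inclusion through $H^{k-1}_q$ and the second through $H^k_q$. Since $s_{2n}(AB)\leq s_n(A)s_n(B)$, their singular values are $O(n^{-(k-r)/2})$ and $O(n^{-(s-k+1)/2})$. Both sequences are square summable.
\end{proof}

\section{The cohomological equation}

\subsection{A priori estimates}

\begin{lemma}\label{lem:HB}
Let $X$ be $H^r_q$ or $B^r_q$, and let $s\geq0$. Suppose that
\begin{equation}\label{eq:apriori}
\|v\|_X\leq C\,|S_\theta v|_s\quad\text{for all $v\in H^\infty_q$ of zero average.}
\end{equation}
Then every $f\in H^s_q$ annihilated by $\Cal I^s_{q,\theta}$ equals $S_\theta u$ for some $u\in X$ with $\|u\|_X\leq C|f|_s$.
\end{lemma}

\begin{proof}
The space $\Cal I^s_{q,\theta}$ is the annihilator of $S_\theta H^\infty_q$. Hence $f=\lim S_\theta v_n$ in $H^s_q$ for some $v_n\in H^\infty_q$, which we may take of zero average. By \eqref{eq:apriori} the sequence $v_n$ is Cauchy in $X$. Its limit is the required solution.
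\end{proof}

\subsection{Resolvent bounds}
The following lemma, again needed only for Theorem A, is a weak form of the theorem of \cite{dB} and \cite{BE}. We include the classical proof by determinants (compare \cite{Ya}, Chapter 6).

\begin{lemma}\label{lem:res}
Let $\Cal H,X,Y$ be separable Hilbert spaces. Let $V$ be an operator on $\Cal H$ with $\|V\|\leq1$, and let $A:\Cal H\to X$ and $B:Y\to\Cal H$ be Hilbert--Schmidt. For almost every $\zeta$ on the unit circle there is a constant $C(\zeta)$ such that
\[
(I-\zeta V)\varphi=By\quad\Longrightarrow\quad\|A\varphi\|\leq C(\zeta)\,\|y\| .
\]
\end{lemma}

\begin{proof}
Define $K:X\oplus Y\to\Cal H$ by $K(x,y)=A^*x+By$. Then
\[
F(z):=K^*(I-zV)^{-1}K,\qquad |z|<1,
\]
is holomorphic with values in the trace class, and $A(I-zV)^{-1}B$ is one of its blocks. If $\psi=(I-zV)^{-1}K\xi$, then $\langle F\xi,\xi\rangle=\langle\psi,(I-zV)\psi\rangle$ has non-negative real part. Therefore $N:=F+F^*+F^*F\geq0$, and
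\[
|\det(I+F)|^2=\det(I+N)\geq1+\|N\|=\|I+F\|^2 .
\]
So $\log|\det(I+F(z))|$ is a non-negative harmonic function which dominates $\log\|I+F(z)\|$. Its mean on the circle $|z|=\rho$ does not depend on $\rho$. By Fatou's lemma, for almost every $\zeta$ there is a sequence $\rho\to1$ along which $\|F(\rho\zeta)\|\leq C(\zeta)<\infty$.

Put $W=\zeta V$ and $E_\rho=(1-\rho)W(I-\rho W)^{-1}$. Then $\|E_\rho\|\leq1$ and
\[
(I-\rho W)^{-1}(I-W)=I-E_\rho .
\]
It follows that $\|E_\rho(I-W)\|\leq2(1-\rho)$, so $E_\rho\to0$ strongly if $I-W$ has dense range. This fails only when $\zeta$ is an eigenvalue of $V^*$. There are at most countably many such $\zeta$, because eigenvectors of a contraction with distinct unimodular eigenvalues are orthogonal. For all other $\zeta$ we have $A\varphi=\lim_{\rho\to1}A(I-\rho\zeta V)^{-1}By$, and the lemma follows.
\end{proof}

\section{The Teichm\"uller flow}

\subsection{The Hodge norm}
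Let $q_t$ be the differential with flat coordinates $(e^{-t}x,e^ty)$. This is the Teichm\"uller orbit of $q$, oriented so that horizontal segments shrink. The area form and the spaces $L^2_q$, $H^1_q$ do not depend on $t$. The $L^2$ norm of a $1$-form in the metric of $q_t$ is given by
\begin{equation}\label{eq:formnorm}
\|a\,dx+b\,dy\|_t^2=e^{2t}|a|_0^2+e^{-2t}|b|_0^2 .
\end{equation}
It changes by a factor at most $e^{|\tau|}$ in time $\tau$.

A square-integrable form $\alpha$ is closed if $\int\alpha\wedge d\phi=0$ for all $\phi\in H^1_q$. The quotient of the closed forms by $dH^1_q$ is the cohomology $H^1(M,\C)$. The quotient norm, also written $\|\cdot\|_t$, is the \emph{Hodge norm} of $q_t$. The volume that it defines on the cohomology is that of the intersection form, so it is independent of $t$.

The pairing $\int\alpha\wedge\beta$ identifies the norm \eqref{eq:formnorm} with its dual norm. Hence, for $f\in L^2_q$, the $\|\cdot\|_t$-distance from $f\,dx$ to the closed forms equals
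\begin{equation}\label{eq:delta}
\delta_t(f):=\sup\Big\{\Big|\int f\,T\phi\,\Big|\;:\;\phi\in H^1_q,\ \int\phi=0,\ \|d\phi\|_t\leq1\Big\}.
\end{equation}

Let $\ell(q)$ be the length of the shortest saddle connection of $q$. Let $P(q):=\lambda_1^{-1/2}$ be its Poincar\'e constant, so that
\begin{equation}\label{eq:poincare}
|\phi|_0\leq P(q_t)\,\|d\phi\|_t\quad\text{for all $\phi\in H^1_q$ of zero average.}
\end{equation}

\subsection{Lyapunov exponents}
For sequences indexed by $n\in\N$, we write $X_n\lea Y_n$ if for every $\epsilon>0$ there is $C_\epsilon$ such that $X_n\leq C_\epsilon e^{\epsilon n}Y_n$ for all $n$. \emph{The constants may depend on $q$ and on fixed exponents, but never on the functions or cohomology classes being estimated.}

\begin{definition}
The differential $q$ is \emph{admissible} if
\begin{enumerate}
\item[(a)] $P(q_n)\lea1$ and $\ell(q_n)^{-1}\lea1$;
\item[(b)] there are a basis $c_1,\dots,c_{2g}$ of $H^1(M,\C)$ and real numbers $\chi_i$ with $\sum\chi_i=0$ and $\|c_i\|_n\lea e^{\chi_in}$.
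\end{enumerate}
\end{definition}

Condition (b) is the forward Lyapunov regularity of the Kontsevich--Zorich cocycle at $q$. Both conditions are Borel. Let $c=\sum z_ic_i$. Since the Hodge volume is constant, Hadamard's inequality gives $|z_i|\leq C\|c\|_n\prod_{j\neq i}\|c_j\|_n$. Thus (b) implies
\begin{equation}\label{eq:coord}
|z_i|\lea e^{-\chi_in}\,\|c\|_n .
\end{equation}

\begin{lemma}\label{lem:generic}
Let $\mu$ be a probability measure on a stratum, invariant under the Teichm\"uller flow. Then $\mu$-almost every $q$ is admissible. If $\mu$ is also $SO(2,\R)$-absolutely continuous, then for $\mu$-almost every $q$ the differential $q^\theta$ is admissible for Lebesgue almost every $\theta$.
\end{lemma}

\begin{proof}
Hodge norms change by a bounded factor in unit time and define a constant volume. So Oseledets' theorem \cite{Os} applies and gives (b) almost everywhere.

By Birkhoff's theorem, almost every forward orbit equidistributes for some probability measure on the stratum. This implies (a), as follows. The function $\Phi=|\log P|+|\log\ell|$ is continuous, because nearby surfaces are related by piecewise affine maps of small distortion. It is also $2$-Lipschitz along orbits. Suppose that $\Phi(q_t)\geq4\epsilon t$ for some $\epsilon\in(0,1)$ and arbitrarily large $t$. Then $\Phi\geq2\epsilon t$ during the time interval $[(1-\epsilon)t,t]$. For any compact set, the orbit thus spends at least a fraction $\epsilon$ of arbitrarily long intervals $[0,t]$ outside it. This contradicts equidistribution.

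For the second assertion, note that admissibility is preserved by every $A\in SL(2,\R)$ which preserves the horizontal line. Indeed, the matrices $\operatorname{diag}(e^{-t},e^t)\,A\operatorname{diag}(e^t,e^{-t})$ are bounded for $t\geq0$, so the metrics of $q_t$ and $(Aq)_t$ are uniformly equivalent. Let $E(q)\subset\R$ be the set of slopes $\tan\theta$ for which $q^\theta$ is not admissible. The direction of slope $\tau$ on $q$ has slope $e^{2t}\tau$ on $q_t$, so $E(q_t)=e^{2t}E(q)$.

Apply Lebesgue's density theorem on each circle orbit. By absolute continuity and the first assertion, $E(q)$ has density zero at $0$ for $\mu$-almost every $q$. Hence the bounded function $m_L(q):=\operatorname{Leb}(E(q)\cap[-L,L])$ satisfies $m_L(q_t)\to0$ almost everywhere as $t\to+\infty$. Since $\mu$ is invariant, $\int m_L\,d\mu=0$ for every $L>0$.
\end{proof}

\section{Smooth solutions}

\subsection{The general case}\label{ss:general}

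\begin{proof}[Proof of Theorem A]
Let $\Cal H=H^{k-1}_q$ and $\partial^\pm=S\pm iT$. The last identity in \eqref{eq:parts}, applied to the derivatives of $v\in H^k_q$, gives
\[
|\partial^+v|_{k-1}^2=|Sv|_{k-1}^2+|Tv|_{k-1}^2=|\partial^-v|_{k-1}^2 .
\]
By the Poincar\'e inequality, $\partial^+$ therefore maps the zero-average functions in $H^k_q$ isomorphically onto a closed subspace of $\Cal H$. Let $G:\Cal H\to H^k_q$ be its inverse on that subspace, and zero on the orthogonal complement. Then $V:=-\partial^-G$ has norm at most $1$. For $v\in H^\infty_q$ of zero average,
\[
(I-e^{2i\theta}V)\,\partial^+v=\partial^+v+e^{2i\theta}\partial^-v=2e^{i\theta}S_\theta v .
\]
Let $A:\Cal H\to H^r_q$ be $G$ followed by the inclusion, and let $B:H^s_q\to\Cal H$ be the inclusion. Both are Hilbert--Schmidt by Lemma~\ref{lem:HS}. Lemma~\ref{lem:res}, with $\varphi=\partial^+v$, gives $|v|_r\leq2C(e^{2i\theta})|S_\theta v|_s$ for almost every $\theta$ and all such $v$. Lemma~\ref{lem:HB} completes the proof.
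\end{proof}

\subsection{Approximate solutions}
In this subsection and the next, $q$ is admissible. The central lemma says that if $f$ is a coboundary, then $f\,dx$ is essentially as close to the exact forms as it is to the closed forms.

\begin{lemma}\label{lem:exact}
Let $a>-1$, $w\in H^1_q$ and $f=Sw$. Suppose that $|f|_0\leq1$ and $\delta_n(f)\lea e^{an}$. Then there are $w_n\in H^1_q$ of zero average, with $w_0=0$, such that
\[
\|f\,dx-dw_n\|_n\lea e^{an},\qquad|w_{n+1}-w_n|_0\lea e^{an}.
\]
The constants depend only on $q$, $a$ and the constants in the hypothesis.
\end{lemma}

\begin{proof}
Choose closed forms $\alpha_n$ with $\alpha_0=0$ and $\|f\,dx-\alpha_n\|_n\lea e^{an}$. Then $\|\alpha_{n+1}-\alpha_n\|_n\lea e^{an}$. Write $[\alpha_n]=\sum_iz_i(n)c_i$. By \eqref{eq:coord},
\begin{equation}\label{eq:incr}
|z_i(n+1)-z_i(n)|\lea e^{(a-\chi_i)n}.
\end{equation}
We claim that $|z_i(n)|\lea e^{(a-\chi_i)n}$. If $\chi_i\leq a$, sum \eqref{eq:incr} from $0$ to $n-1$. If $\chi_i>a$, observe that $\alpha_n$ is cohomologous to
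\[
\alpha_n-dw=(\alpha_n-f\,dx)-Tw\,dy ,
\]
and that $\|Tw\,dy\|_n=e^{-n}|Tw|_0$. Since $\chi_i>a>-1$, \eqref{eq:coord} shows that $z_i(n)\to0$. This is the only use of $w$. We may now sum \eqref{eq:incr} from $n$ to $\infty$, which proves the claim.

By the claim and (b), $\|[\alpha_n]\|_n\lea e^{an}$. The left side is the distance from $\alpha_n$ to the exact forms, so there are $w_n$ satisfying the first estimate. Then $\|d(w_{n+1}-w_n)\|_n\lea e^{an}$, and the second estimate follows from \eqref{eq:poincare} and (a).
\end{proof}

\begin{proposition}\label{prop:sob}
Let $0\leq r<\sigma<1$. Let $v\in H^\infty_q$ have zero average and satisfy $|Sv|_{1+\sigma}\leq1$. Then $|v|_r\leq C(q,r,\sigma)$, and there are $u_n\in H^1_q$ with
\begin{equation}\label{eq:approx}
|v-u_n|_0+e^{-n}|Tu_n|_0\lea e^{-\sigma n}.
\end{equation}
\end{proposition}

\begin{proof}
Put $f=Sv$ and $F=Tf=S(Tv)$, so that $|F|_\sigma\leq1$. Every test function $\phi$ in the definition \eqref{eq:delta} of $\delta_n$ satisfies
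\begin{equation}\label{eq:test}
|S\phi|_0\leq e^{-n},\qquad|T\phi|_0\leq e^n,\qquad|\phi|_0\lea1 .
\end{equation}

\emph{Step 1: the derivative.} Write $F=F'+F''$, where $F'$ is the part of the eigenfunction expansion with $1+\lambda_j\leq e^{2n}$. Then $|TF'|_0\leq e^{(1-\sigma)n}$ and $|F''|_0\leq e^{-\sigma n}$. From \eqref{eq:test} and
\[
\int F\,T\phi=-\int(TF')\,\phi+\int F''\,T\phi
\]
we get $\delta_n(F)\lea e^{(1-\sigma)n}$. Apply Lemma~\ref{lem:exact} with $w=Tv$ and $a=1-\sigma>0$, and sum the increments. We obtain $w_n\in H^1_q$ with
\begin{equation}\label{eq:step1}
|F-Sw_n|_0\lea e^{-\sigma n},\qquad|w_n|_0\lea e^{(1-\sigma)n}.
\end{equation}

\emph{Step 2: the function.} From \eqref{eq:test}, \eqref{eq:step1} and
\[
\int f\,T\phi=-\int F\,\phi=-\int(F-Sw_n)\,\phi+\int w_n\,S\phi
\]
we get $\delta_n(f)\lea e^{-\sigma n}$. Apply Lemma~\ref{lem:exact} with $w=v$ and $a=-\sigma$. We obtain $u_n\in H^1_q$ of zero average, with $u_0=0$ and
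\begin{equation}\label{eq:step2}
\|f\,dx-du_n\|_n\lea e^{-\sigma n},\qquad|u_{n+1}-u_n|_0\lea e^{-\sigma n}.
\end{equation}

\emph{Step 3: summation.} By \eqref{eq:poincare} and (a),
\[
|v-u_n|_0\leq P(q_n)\big(\|f\,dx-du_n\|_n+e^{-n}|Tv|_0\big)\longrightarrow0 .
\]
So $v-u_n=\sum_{m\geq n}(u_{m+1}-u_m)$, and \eqref{eq:approx} follows from \eqref{eq:step2}. The bounds \eqref{eq:step2} also give $|u_{n+1}-u_n|_1\lea e^{(1-\sigma)n}$. H\"older's inequality in \eqref{eq:norm1} yields $|u|_r\leq|u|_0^{1-r}|u|_1^r$. Hence $|u_{n+1}-u_n|_r\lea e^{(r-\sigma)n}$, and summing over $n$ bounds $|v|_r$.
\end{proof}

\subsection{Uniform bounds}

\begin{lemma}\label{lem:rect}
Consider a translation surface whose shortest saddle connection has length $\ell$. Every closed vertical segment $I$ in $M\setminus\Sigma$ of length at most $\ell/4$ is a side of a flat rectangle of width $\ell/4$ embedded in $M\setminus\Sigma$.
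\end{lemma}

\begin{proof}
Slide $I$ horizontally in both directions. Suppose that it meets $\Sigma$ within distance $\ell/4$ on both sides. Then a first point met on the left and a first point met on the right are joined, across the swept rectangle, by a saddle connection shorter than $\ell$. This is impossible, so on one side we obtain an immersed rectangle of width $\ell/4$.

If two of its points had the same image, the segment between them would be a closed geodesic shorter than $\ell$. The boundary of the maximal cylinder around this geodesic would again contain a saddle connection shorter than $\ell$.
\end{proof}

\begin{proposition}\label{prop:sup}
Under the hypotheses of Proposition~\ref{prop:sob}, we have $|v|_{L^\infty}\leq C(q,\sigma)$.
\end{proposition}

\begin{proof}
For almost every point $p$, the upward vertical ray from $p$ avoids $\Sigma$. Let $I_n$ be its initial segment of length $h=e^{-n}$, and let $A_n$ be the mean of $v$ on $I_n$. Then $A_n\to v(p)$. All constants below are independent of $p$.

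Put $m=[(1-\sigma/2)n]$. By (a), there is $n_0=n_0(q,\sigma)$ such that
\[
e^{m-n}\leq\ell(q_m)/4\quad\text{and}\quad e^m\ell(q_m)/4\geq L:=e^{(1-\sigma)n}\qquad\text{for }n\geq n_0 .
\]
Lemma~\ref{lem:rect}, applied to $q_m$, then gives an embedded rectangle with side $I_n$ and $q$-width at least $L$. Shorten it to $R=[0,L]\times[0,h]$, where $I_n=\{x=0\}$, $\partial_x=\pm S$ and $\partial_y=T$. Its area is $|R|=e^{-\sigma n}$.

For $\psi\in H^1_q$, let $J\psi(x)$ be the mean of $\psi(x,\cdot)$ on $[0,h]$ minus its mean on $[0,h/e]$. For almost every $x$,
\[
|J\psi(x)|\leq\frac4h\int_0^h|\psi(x,y)|\,dy,\qquad
|J\psi(x)|\leq\int_0^h|T\psi(x,y)|\,dy .
\]
With $f=Sv$ and $u_n$ as in \eqref{eq:approx}, we have
\[
A_n-A_{n+1}=Jv(0)=J(v-u_n)(x)+Ju_n(x)\mp\int_0^xJf(x')\,dx' .
\]
Use the first bound for $v-u_n$ and the second for $u_n$ and $f$. Averaging over $x\in[0,L]$ and applying the Cauchy--Schwarz inequality on $R$, we get
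\[
|A_n-A_{n+1}|\leq\frac{4|v-u_n|_0+h|Tu_n|_0}{|R|^{1/2}}+|R|^{1/2}|Tf|_0\lea e^{-\sigma n/2}.
\]
The right side is summable. Finally, for $n=n_0$, comparing $A_n$ with the mean of $v$ on $R$ gives $|A_{n_0}|\leq|R|^{-1/2}(|v|_0+L|f|_0)\leq C(q,\sigma)$.
\end{proof}

\subsection{The generic case}\label{ss:generic}

\begin{proof}[Proof of Theorem B]
By Lemma~\ref{lem:generic}, after replacing $q$ with $q^\theta$, it suffices to treat the horizontal field $S$ of an admissible differential. Let $k=[r]$. Since $r<s-1$, there is $\sigma$ with $r-k<\sigma<1$ and $k+1+\sigma\leq s$.

Let $v\in H^\infty_q$ have zero average. Each derivative $S^iT^jv$ also lies in $H^\infty_q$ and has zero average. By Propositions~\ref{prop:sob} and~\ref{prop:sup} and homogeneity, for $i+j\leq k$,
\[
|S^iT^jv|_{r-k}+|S^iT^jv|_{L^\infty}\leq C\,|S^iT^jSv|_{1+\sigma}\leq C'\,|Sv|_s .
\]
Summing over $i,j$ gives $|v|_{r,\infty}\leq C''|Sv|_s$. Lemma~\ref{lem:HB} completes the proof.
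\end{proof}

\begin{remark}
The proof applies to every admissible differential. Chaika and Eskin (\cite{CE}, Theorems 1.1 and 1.2) showed that, for every $q$ of area one and almost every $\theta$, the Teichm\"uller orbit of $q^\theta$ equidistributes for a probability measure and satisfies the conclusion of Oseledets' theorem for the Kontsevich--Zorich cocycle. As in Lemma~\ref{lem:generic}, $q^\theta$ is then admissible. So the conclusion of Theorem B holds on every surface in almost every direction; the corresponding extension of \cite{MMY05} is noted in \cite{CE}. This relies on the measure classification of Eskin and Mirzakhani, which plays no part in the proofs of Theorems A and B.
\end{remark}

\end{document}
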